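\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=20mm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\gaff}{\hat{\g}}
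\newcommand{\naff}{\hat{\fn}}
\newcommand{\Vk}{\mathsf{V}^k}
\newcommand{\Imax}{\mathsf{I}}
\newcommand{\HC}{\mathcal{HC}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fuse}{\boxtimes}
\newcommand{\hten}{\mathbin{\widehat{\otimes}}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\allowdisplaybreaks

\begin{document}

\title[Fusion and rigidity for admissible Harish-Chandra modules]{Fusion and rigidity for Harish-Chandra modules over simple admissible affine vertex operator algebras of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

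\begin{abstract}
We prove that the Harish-Chandra modules over the simple affine vertex operator algebras of $\fsl_{n+1}$ and $\fso_{n+1}$, taken with respect to $GL_n$ and $Spin_n$, form braided ribbon categories at every admissible level and in every rank. For $\fsl_2$ these are the weight modules. In higher rank they include relaxed highest weight modules with infinite-dimensional weight spaces, which lie outside the existing tensor product theories. The proof applies whenever the associated variety is covered by the cotangent bundle of a spherical flag variety. It uses no free field realisation and no classification of modules. Its main tool is an affine Jacquet functor at a generic Borel subalgebra, which bounds both the lengths of modules and the dimensions of spaces of conformal blocks.
\end{abstract}

\maketitle

\section{Introduction}

Simple affine vertex operator algebras at admissible level are the main testing ground for the idea that the structure of rational conformal field theory survives the loss of semisimplicity and finiteness. The first evidence was the modular invariance of admissible characters found by Kac and Wakimoto \cite{KW}. Creutzig and Ridout \cite{CR} later showed that highest weight modules are too few to support a sensible Verlinde formula, and that relaxed highest weight modules and spectral flows have to be included. Since then it has been expected that these larger classes of modules fit into braided ribbon categories.

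For $\fsl_2$ this is now a theorem. Creutzig \cite{C1} constructed the braided monoidal structure on weight modules. Rigidity was proved by Nakano, Orosz Hunziker, Ros Camacho and Wood \cite{NORW}, together with the fusion rules, and independently by Creutzig, McRae and Yang \cite{CMY}. Creutzig \cite{C2} derived the Verlinde formula, and Creutzig and Lentner \cite{CL} have identified the category in terms of quantum $\fsl_{2|1}$. All of these works rest on a complete classification of modules and on coset or free field realisations special to rank one.

In higher rank, the known tensor categories consist of ordinary modules \cite{CHY,C3}. The general results of Huang \cite{Hu2} on the existence of fusion products, and of McRae \cite{McR} on rigidity, concern $C_1$-cofinite modules, and relaxed highest weight modules with infinite-dimensional top spaces are not of this kind. Such modules have been classified when their weight spaces are finite-dimensional \cite{AFR,KR}, and a Verlinde formula has been proposed for $\fsl_3$ at level $-\frac32$ \cite{KRW}. One difficulty is already visible on top spaces. The tensor product of an infinite-dimensional highest weight module with a lowest weight module has infinite-dimensional weight spaces. For $\fsl_2$ this is cured by fixing a central character, but in higher rank it usually is not. The resulting modules are not strongly graded, so the theory of Huang, Lepowsky and Zhang \cite{HLZ} does not apply to them.

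The purpose of this paper is to extend the rigidity theorem of \cite{NORW,CMY}, together with the existence of the tensor structure, to arbitrary rank. The starting point is that weight modules over $\fsl_2$ are the Harish-Chandra modules of the real form $\mathfrak{su}(1,1)$. We therefore replace the Cartan subgroup by a reductive subgroup $K$ and consider modules that are integrable over $K[[t]]$. Our main result, Theorem~\ref{thm:main}, states that the finitely generated modules of this kind which have a contragredient form a locally finite braided ribbon category, provided that $K$ acts spherically on a suitable flag variety. This holds at \emph{every} admissible level for
\begin{equation}\label{eq:pairs}
(\g,K)=(\fsl_{n+1},GL_n)\quad\text{and}\quad(\g,K)=(\fso_{n+1},Spin_n),
\end{equation}
that is, for the real forms $\mathfrak{su}(n,1)$ and $\fso(n,1)$. The categories contain all finitely generated $K$-integrable modules of positive energy, among them modules whose top spaces are principal series representations. To our knowledge, even the existence of fusion products for these modules was open in rank greater than one.

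The proof is modelled on the theory of real groups, where Harish-Chandra modules are controlled by their coinvariants for a generic nilpotent subalgebra \cite{BB}. We introduce an affine version $J$ of this Jacquet functor. Sphericity gives an exponential upper bound on its dimension, by a variant of the argument that the global nilpotent cone is Lagrangian \cite{La,Gi}. Degenerating the sphere to a nodal curve shows that $J$ detects every module that takes part in a non-zero intertwining operator. These two facts replace $C_1$-cofiniteness. The tensor structure is then built along the lines of Kazhdan and Lusztig \cite{KL}, Miyamoto \cite{Mi}, Huang \cite{Hu1,Hu2} and Moriwaki \cite{Mo}. The idea of deducing rigidity from a linear relation among $n!$ braids is due to Etingof and Penneys \cite{EP}, and its extension to negligible objects is in \cite{McR}. The theorem of \cite{McR} needs an abelian category with a duality functor. We obtain these only as consequences of rigidity, so we give a direct version of the argument.

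We do not compute fusion rules or projective covers in higher rank. We also do not know whether the existence of a contragredient, which is part of our definition, is automatic. The results of \cite{CL} and the proof of Gaiotto's conjecture for $GL(n|n+1)$ at generic parameter \cite{BFT} suggest that the first family in \eqref{eq:pairs} is governed by quantum $\fsl_{n+1|n}$, but we do not address this.

This paper is organised as follows. Section~\ref{sec:algebras} introduces the algebras, modules and conformal blocks that we use, and states the main theorem. Section~\ref{sec:upper} bounds generic coinvariants from above. Section~\ref{sec:lower} defines the Jacquet functor and proves the complementary non-vanishing result. In Section~\ref{sec:fusion} we construct a braided monoidal category $\cS$ of modules detected by $J$. In Section~\ref{sec:rigidity} we show that the rigid objects of $\cS$ are exactly the Harish-Chandra modules, and deduce the main theorem.

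\section{Algebras and categories of modules}\label{sec:algebras}

\subsection{Affine vertex algebras}

Let $\g=\fn_-\oplus\ft\oplus\fn_+$ be a simple complex Lie algebra with simply connected group $G$ and Borel subalgebras $\fb_\pm=\ft\oplus\fn_\pm$. We identify $\g$ with $\g^*$ by the normalised invariant form $(\,,\,)$. Let $\gaff$ be the affinisation of $\g$ and write $x_j=x\otimes t^j$. Fix a level $k\neq-h^\vee$. Let $\Vk$ be the universal affine vertex operator algebra with its Sugawara operators $L_j$, let $\Imax$ be its maximal ideal, and let $V=\Vk/\Imax$. Recall that $V$ is isomorphic to its contragredient. By a \emph{module} we mean a smooth $\gaff$-module of level $k$ on which the fields $Y(a,t)$, $a\in\Imax$, vanish. No grading is assumed.

The image of $\Imax$ in $\Vk/C_2(\Vk)=\CC[\g]$ is a homogeneous ideal $I$. Its zero set is the \emph{associated variety} $X_V$.

\begin{prop}[Arakawa \cite{Ar1}]\label{thm:arakawa}
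If $k=-h^\vee+\frac uv$ is admissible, with $u,v$ coprime, then $X_V$ consists of nilpotent elements. For $\g=\fsl_{n+1}$ one has $X_V=\{x\mid x^v=0\}$.
\end{prop}

Put $\naff_\pm=\fn_\pm\oplus t^{\pm1}\g[t^{\pm1}]$. We grade $\gaff$ by the height $\hgt(x_j)=j\mathsf h+\hgt(x)$, where $\mathsf h$ is the Coxeter number. The operator $D=\mathsf hL_0-\rho^\vee_0$ satisfies $[D,\xi]=-\hgt(\xi)\xi$ for homogeneous $\xi$.

\begin{lemma}\label{thm:bfunction}
If $X_V$ consists of nilpotent elements, then there is a non-zero $b\in\CC[s]$ such that $b(D)$ annihilates every $\naff_+$-invariant vector in every module.
\end{lemma}
\begin{proof}
The vectors annihilated by $t\g[t]$ form a module over Zhu's algebra of $V$. This is a quotient of $\cU(\g)$ whose associated graded algebra is a quotient of $\CC[\g]/I$ \cite{ALY}. Hence the centre of $\cU(\g)$ acts on them through a fixed finite-dimensional quotient. By the Harish-Chandra isomorphism, $\cU(\ft)$ acts on the $\naff_+$-invariants through a fixed finite-dimensional quotient, and on these vectors $D$ acts as an element of $\cU(\ft)$.
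\end{proof}

Let $\Omega\supset\CC$ be a field. An element $g\in G(\Omega[[t]])$ acts on $\gaff$, with scalars extended to $\Omega$, by an automorphism $\Ad_g$. For a module $M$ we write $M^g$ for $M\otimes\Omega$ with $\xi$ acting as $\Ad_g\xi$. This is again a $V$-module, over $\Omega$. Indeed, $G(\Omega[[t]])$ is generated by root subgroups, and commutators with currents preserve the fields coming from $\Imax$. If $\Omega'\supset\Omega$, we call a point of $G(\Omega'[[t]])^r$ \emph{generic over $\Omega$} if evaluation at this point is injective on $\Omega\otimes\CC[G[[t]]^r]$.

\subsection{Spherical triples}

Let $K\subset G$ be a connected reductive subgroup with Lie algebra $\fk$. A normal $K$-variety is \emph{spherical} if a Borel subgroup of $K$ has a dense orbit in it. For a parabolic subgroup $P\subset G$ and $\sigma\in G/P$, let $\fu_\sigma\cong T^*_\sigma(G/P)$ be the nilradical of the Lie algebra of the stabiliser of $\sigma$.

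\begin{defn}\label{def:spherical}
The triple $(\g,K,k)$ is \emph{spherical} if there is a parabolic subgroup $P$ such that $G/P$ is a spherical $K$-variety and $X_V\subset\bigcup_{\sigma\in G/P}\fu_\sigma$.
\end{defn}

\begin{prop}\label{thm:examples}
The following triples are spherical.
\begin{enumerate}
\item $(\fsl_{n+1},GL_n,k)$ for $n\geq1$ and $(\fso_{n+1},Spin_n,k)$ for $n\geq4$, where $k$ is any admissible level or, more generally, any non-critical level for which $X_V$ consists of nilpotent elements.
\item $(\fsl_{a+b},S(GL_a\times GL_b),k)$, where $k$ is admissible with denominator $2$.
\item $(\g,G,k)$, where $k$ is any non-critical level for which $X_V$ consists of nilpotent elements.
\end{enumerate}
\end{prop}
\begin{proof}
In (1) and (3) take $P$ to be a Borel subgroup. The flag variety is spherical for the pairs in (1) because their branching rules are multiplicity free \cite{Kr}. In (2) take $G/P$ to be the Grassmannian of $\lfloor\frac{a+b}2\rfloor$-planes. It is spherical \cite{AP}, and the $\fu_\sigma$ cover the matrices of square zero. Now use Proposition~\ref{thm:arakawa}.
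\end{proof}

From now on we fix a spherical triple and a subgroup $P$ as in Definition~\ref{def:spherical}. We use sphericity only through the following fact.

\begin{prop}[Luna, Vust {\cite[\S4.10]{LV}}; see also \cite{GN}]\label{thm:LV}
If $O$ is a spherical homogeneous $K$-variety, then $K(\CC[[t]])$ has countably many orbits on $O(\CC((t)))$. Consequently $K(\CC[t]/t^N)$ has finitely many orbits on $(G/P)(\CC[t]/t^N)$ for every $N$.
\end{prop}

To obtain the second statement from the first, recall that $G/P$ is a finite union of spherical orbits $O$. Every jet lifts to an arc, and every arc lies in some $O(\CC((t)))$. So there are countably many orbits on jets, and a complex variety with countably many orbits has finitely many.

\subsection{Harish-Chandra modules}

\begin{defn}\label{def:HC}
Let $M$ be a module.
\begin{enumerate}
\item $M$ is \emph{$K$-integrable} if it is a sum of finite-dimensional simple $\fk$-modules, and each vector is annihilated by all products $x^1_{j_1}\cdots x^r_{j_r}$ with $x^i\in\fk$, $j_i>0$ and $\sum j_i$ sufficiently large. The centre of $\fk$ may act with arbitrary complex weights.
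\item $M$ is \emph{graded} if it is the sum of the generalised eigenspaces $M_{[h]}$ of $L_0$. It is \emph{M\"obius} if, in addition, $L_1$ acts locally nilpotently.
\item A pairing between modules $Y$ and $M$ is \emph{invariant} if $\langle x_jy,m\rangle=-\langle y,x_{-j}m\rangle$ for all $x\in\g$ and $j\in\ZZ$. A \emph{contragredient} of $M$ is a $K$-integrable M\"obius module that has a non-degenerate invariant pairing with $M$.
\item $M$ is a \emph{Harish-Chandra module} if it is finitely generated, $K$-integrable and M\"obius, and has a contragredient.
\end{enumerate}
We denote the category of Harish-Chandra modules by $\HC$.
\end{defn}

In the definition of weight modules, the existence of contragredients is ensured by a lower bound on conformal weights. The same bound suffices here.

\begin{prop}\label{thm:criterion}
Let $M$ be finitely generated, graded and $K$-integrable. Suppose that the real parts of the conformal weights are bounded below on each weight space for the centre of $\fk$. Then $M$ is a Harish-Chandra module.
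\end{prop}
\begin{proof}
Let $M_{\pi,h}$ be the $\pi$-isotypic component of $M_{[h]}$ for $\fk$. The space $M'=\bigoplus_{\pi,h}M_{\pi,h}^*$ is stable under the transposes of all modes. A mode $x_j$, a product of modes of $\fk$, or a power of $L_1$ takes $M_{\pi,h}^*$ to functionals supported on a fixed finite set of central weights. If its degree is large, the lower bound forces these functionals to vanish. So $M'$ is smooth, $K$-integrable and M\"obius, and in the same way $M$ is M\"obius. The usual formula for contragredient fields \cite{FHL} shows that $M'$ is a $V$-module.
\end{proof}

Thus $\HC$ contains all finitely generated $K$-integrable graded modules of positive energy, and their spectral flows along coweights that are central in $\fk$. For $\g=\fsl_2$ and $K=GL_1$ it is the category of finitely generated weight modules, with complex weights allowed (Remark~\ref{rem:sl2}).

\begin{remark}
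Let $\g=\fsl_{n+1}$ with $n\geq2$, and let $k=-n-1+\frac uv$ be admissible with $v\geq3$. Consider the functions $x_0^ay_0^b\,p(x_1,\dots,x_n,y_1,\dots,y_n)$, with $p$ polynomial, that have bidegree $(-\frac uv,-\frac uv)$ on the cone $\sum_{i=0}^nx_iy_i=0$. They span a principal series module for $\mathfrak{su}(n,1)$, whose weight spaces are infinite-dimensional. Its annihilator contains that of the simple parabolic Verma module of highest weight $-\frac uv(\omega_1+\omega_n)$, which is an admissible weight. By \cite{Ar2} it is a module over Zhu's algebra, and hence the top space of an object of $\HC$.
\end{remark}

Logarithmic intertwining operators \cite{HLZ} make sense for arbitrary graded modules, so we can state our main result.

\begin{theorem}\label{thm:main}
Let $(\g,K,k)$ be a spherical triple.
\begin{enumerate}
\item Harish-Chandra modules have finite length and finite-dimensional morphism spaces. Their subquotients are Harish-Chandra modules. Contragredients are unique up to isomorphism and are Harish-Chandra modules.
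\item For $M_1,M_2\in\HC$, the functor sending $W\in\HC$ to the space of intertwining operators of type $\binom W{M_1,\,M_2}$ is represented by an object $M_1\fuse M_2$ of $\HC$. Products and iterates of intertwining operators converge, and their analytic continuation makes $\HC$ a braided monoidal category with unit $V$.
\item $\HC$ is rigid, with duals given by contragredients, and it is a ribbon category with twist $\mathrm e^{2\pi\mathrm iL_0}$.
\end{enumerate}
\end{theorem}

\subsection{Conformal blocks}

Let $\cO_n=\CC[z_1,\dots,z_n,\prod_{i<j}(z_i-z_j)^{-1}]$. Let $M_1,\dots,M_n,W$ be graded modules and put $M=M_1\otimes\dots\otimes M_n$. For a $\CC[z_1,\dots,z_n]$-module $R$, let $W\hten R$ be the space of families $(w_h)\in\prod_hW_{[h]}\otimes R$ that are supported on finitely many sets $h_0+\ZZ_{\geq0}$. Let $\varphi$ be a rational function of $t$, with coefficients in $\cO_n$ and with poles only at the $z_i$ and $\infty$. Then $x\otimes\varphi$ acts on $M\otimes\cO_n$ by the sum of its expansions in the variables $t_i=t-z_i$. If $R$ is an $\cO_n$-module, it acts on $W\hten R$ by its expansion at $\infty$.

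\begin{defn}
Let $R$ be an $\cO_n$-module. An $R$-valued \emph{block} of type $\binom W{M_1,\dots,M_n}$ is a linear map $\Psi\colon M\to W\hten R$ satisfying the Ward identities
\begin{equation}\label{eq:ward}
(x\otimes\varphi)\Psi(m)=\Psi\bigl((x\otimes\varphi)m\bigr).
\end{equation}
If $R=\CC$, with $\cO_n$ acting by evaluation at a configuration $z$, we call $\Psi$ a \emph{block at $z$}.
\end{defn}

Blocks at $(1,0)$ are $P(1)$-intertwining maps. They correspond to intertwining operators through $\Psi(m_1\otimes m_2)=\cY(m_1,1)m_2$. The following facts are standard (see \cite[Ch.~9, 10]{FBZ}). We recall the proofs because our modules are not lower bounded.

\begin{lemma}\label{thm:blocks}\leavevmode
\begin{enumerate}
\item The identity \eqref{eq:ward} holds for every $a\in\Vk$ in place of $x$, with $a\otimes\varphi$ acting as $\Res\varphi\,Y(a,-)$. In particular, for $j\geq-1$,
\begin{equation}\label{eq:virward}
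L_j\Psi(m)=\sum_{i=1}^n\sum_{l\geq-1}\tbinom{j+1}{l+1}z_i^{j-l}\,\Psi(L^{(i)}_lm),
\end{equation}
where the superscript indicates the tensor factor. Inserting the vacuum identifies blocks of type $\binom W{V,M_1,\dots,M_n}$ with those of type $\binom W{M_1,\dots,M_n}$.
\item If the $M_i$ are $K$-integrable, the components $\Psi(m)_h$ of a block at a point span a smooth $K$-integrable submodule of $W$. This remains true if $W$ is any $\CC$-graded representation of the modes $x_j$, smooth or not.
\item For M\"obius modules $X,Y$, invariant pairings between $Y$ and $X$ correspond bijectively, and naturally in $X$ and $Y$, to blocks at $(1,0)$ of type $\binom V{Y,\,X}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\Psi_\vac(m;s)=\Psi(m)$ and $\Psi_{x_{-l}a}(m;s)=\xi\Psi_a(m;s)-\Psi_a(\xi m;s)$, where $\xi=x\otimes(t-s)^{-l}$. Each component of $\Psi_a(m;s)$ is rational in $s$, with poles at the $z_i$ and $\infty$. By induction and the associator formula, its expansions at these points are $\Psi(Y(a,s-z_i)^{(i)}m)$ and $Y(a,s)\Psi(m)$. The residue theorem gives the first claim. The map $a\otimes m\mapsto\Psi_a(m;s)$ is the unique extension of $\Psi$ to an additional insertion of $\Vk$ at $s$, and it vanishes for $a\in\Imax$.

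(2) If $\varphi$ agrees with $t^j$ to high enough order at $\infty$, then $x_j\Psi(m)_h$ is a component of $\Psi((x\otimes\varphi)m)$. So the span is a submodule. By \eqref{eq:ward} for polynomial $\varphi$, the spaces $\g[t]\Psi(m)$ and $\cU(\fk[t])\Psi(m)$ are finite-dimensional, and the second is semisimple over $\fk$. Their conformal weights are therefore bounded below. This gives smoothness and integrability.

(3) An invariant pairing is a $\g[t,t^{-1}]$-invariant functional with $X$ inserted at $0$ and $Y$ at $\infty$. Apply the M\"obius map $t\mapsto t/(1+t)$. The resulting changes of local coordinates are implemented by $\mathrm e^{\pm L_1}$ and $\mathrm e^{\pi\mathrm iL_0}$. So pairings correspond to functionals on $Y\otimes X$, inserted at $(1,0)$, that are invariant under $\g$-valued functions regular at $\infty$. As $\Vk$ is an induced module, these correspond to blocks whose target is the graded dual of $\Vk$. By (1), the components of such a block span a $V$-module. They therefore vanish on $\Imax$ and lie in $V'\cong V$.
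\end{proof}

\section{Upper bounds for coinvariants via spherical varieties}\label{sec:upper}

Put $\fh_N=\fk[t]+t^N\g[t]$ for $N\geq1$. An \emph{$N$-frame} is a finite-dimensional $\fh_N$-module on which $\fk$ acts semisimply, $t\fk[t]$ acts nilpotently and $t^N\g[t]$ acts as zero. A module is finitely generated and $K$-integrable if and only if it is generated by a subspace that is an $N$-frame for some $N$. For an $N$-frame $E$, let $P(E)$ be the largest quotient of the induced $\gaff$-module that is a $V$-module. Then $\Hom(P(E),W)=\Hom_{\fh_N}(E,W)$ for every module $W$.

Throughout this section we fix fields $\CC\subset\Omega\subset\Omega'$ and distinct points $z_1,\dots,z_r\in\Omega$, where $r\geq1$. We also mark the point $p_-=\infty$ and, optionally, one further point $p_+\in\Omega$. Let $\fo$ be the Lie algebra of $\g$-valued rational functions $\xi$ over $\Omega'$ that are regular away from the $z_i$ and satisfy $\xi(p_\pm)\in\fn_\pm$. Let $(g_i)\in\prod_iG(\Omega'[[t_i]])$ be generic over $\Omega$.

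Let $\cH$ be the space of $\g$-valued rational one-forms $\phi$ that are regular away from the marked points, have at most simple poles at $p_\pm$ with residues in $\fb_\pm$, and satisfy
\begin{equation}\label{eq:higgs}
\Ad_{g_i}\phi\in\bigl(t_i^{-N}\fk^\perp[[t_i]]+\g[[t_i]]\bigr)\dd t_i,\qquad i=1,\dots,r.
\end{equation}
By the strong residue theorem, $\cH$ is the dual of the quotient of $\bigoplus_i\g((t_i))$ by the sum of $\fo$ and the closures of the $\Ad_{g_i}^{-1}\fh_N$. Its dimension is at most $2rN\dim\g$.

\begin{lemma}\label{thm:verystable}
If $\phi\in\cH\otimes\overline{\Omega'}$ takes values in $X_V$, then $\phi=0$.
\end{lemma}
\begin{proof}
The statement is insensitive to field extensions. So we may work over the algebraic closure $L$ of the function field of $G[[t]]^r$ over $\Omega$, with $(g_i)$ the tautological point. By Definition~\ref{def:spherical} there are a finite cover $\Sigma\to\PP^1_L$, with $\Sigma$ smooth and projective, and a morphism $\sigma\colon\Sigma\to G/P$ such that $\phi$ takes values in $\fu_\sigma$. Thus $\phi$ is a rational one-form on $\Sigma$ with values in $\sigma^*T^*(G/P)$.

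Let $\partial$ be a derivation of $L$ over $\Omega$, extended to $L(\Sigma)$ by $\partial t=0$. Since $G/P$ is defined over $\CC$, the derivative $\partial\sigma$ is a rational section of $\sigma^*T(G/P)$. We compute the residues of the one-form $\omega=\langle\phi,\partial\sigma\rangle$. Let $c\in\Sigma$ lie over $z\in\PP^1(L)$. Choose a local parameter $s$ with $s^e=t-z$, or with $s^e=1/t$ if $z=\infty$. Let $\partial_0$ be the coefficientwise action of $\partial$ on $L((s))$.

If $z$ is not marked, then $\partial=\partial_0-(\partial z)\frac{\dd}{\dd t}$. Writing $\phi=\phi_0\,\dd t$, we find
\[
\omega=\langle\phi_0,\partial_0\sigma\rangle\,\dd t-(\partial z)\langle\phi_0,\dd\sigma\rangle,
\]
which is regular at $c$. At marked points $\partial=\partial_0$.

Suppose that $z=p_\pm$. The unipotent group of $\fn_\pm$ has finitely many orbits on $G/P$, all defined over $\CC$. So the derivative of $\sigma(c)$ is tangent to its orbit, and $\partial\sigma=\eta\cdot\sigma$ for some $\eta\in\fn_\pm+s\g[[s]]$. Hence $\omega=(\phi,\eta)$ is regular at $c$.

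Suppose that $z=z_i$. By Proposition~\ref{thm:LV}, the jet of $g_i\sigma$ modulo $s^{eN}$ lies in one of finitely many orbits, all defined over $\CC$. So $\partial(g_i\sigma)=\eta\cdot g_i\sigma$ for some $\eta\in\fk[[s]]+s^{eN}\g[[s]]$. By \eqref{eq:higgs}, the form $(\Ad_{g_i}\phi,\eta)$ is regular. Hence $\Res_c\omega=-e\Res_{z_i}(\phi,g_i^{-1}\partial g_i)$.

The residue theorem on $\Sigma$ now gives $\sum_i\Res_{z_i}(\phi,g_i^{-1}\partial g_i)=0$. Taking $\partial$ to be an invariant vector field, we can make $(g_i^{-1}\partial g_i)$ any element of $\bigoplus_i\g[t_i]$. So $\phi$ is regular at every $z_i$. Then either $\phi=0$, or $\phi=x\,\dd t/(t-p_+)$ with $x\in\fb_+\cap\fb_-=\ft$. In the second case $x$ is also nilpotent, so it is zero.
\end{proof}

If a module is generated by a frame $E$, we filter it by the number of modes applied to $E$. We call this the PBW filtration.

\begin{prop}\label{thm:upper}
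There is a constant $C$, depending only on $V$, with the following property. Let $M_i$ be generated by an $N$-frame $E_i$, and give $M=\bigotimes_{i=1}^rM_i^{g_i}$ the PBW filtration. Then
\[
\dim_{\Omega'}\bigl(\gr M/\fo\cdot\gr M\bigr)\leq C^{rN}\prod_i\dim E_i,
\]
where $\fo$ acts on $\gr M$ by operators of degree one.
\end{prop}
\begin{proof}
Since $\fh_N$ preserves the PBW filtration of $M_i$, the quotient is a module over the polynomial ring $\Omega'[\cH]$, generated by $\bigotimes_iE_i$. Let $I$ be generated by forms of degree at most $d$. Such a generator $p$ is the image of some $a\in\Imax$. This vector is the sum of $p(x_{-1})\vac$ and terms with fewer than $\deg p$ modes. The leading term of the relation $Y(a,t_1)=0$ on $M_1$ says that all Laurent coefficients of $p(\Ad_{g_1}\phi(t_1))$, regarded as polynomials in $\phi\in\cH$, annihilate the quotient.

A common zero $\phi$ of these polynomials takes values in $X_V$, so it vanishes by Lemma~\ref{thm:verystable}. The ideal that they generate therefore contains a regular sequence of $\dim\cH$ forms of degree $d$, and it has codimension at most $d^{\dim\cH}$. We may take $C=d^{2\dim\g}$.
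\end{proof}

\begin{remark}\label{rem:sl2}
Let $\g=\fsl_2$ and $K=GL_1$, and let $M$ be generated by an $N$-frame stable under $L_0$. Then $\gr M$ is spanned by monomials in the $h_j$ with $j<0$ and the $e_j,f_j$ with $j<N$. The relations used above give $4e(t)f(t)=-h(t)^2$ on the support of $\gr M$, and $h(t)$ has no pole. So $e_if_j$ acts nilpotently for each of the finitely many pairs with $i+j\geq-1$. After removing boundedly many factors, a non-zero monomial of given $h_0$-weight is thus a product of modes $h_j$ and of pairs $e_if_j$ with $i+j\leq-2$. Hence each $h_0$-eigenspace of $M$ is lower bounded, with finite-dimensional conformal weight spaces. Together with Proposition~\ref{thm:criterion} and Proposition~\ref{thm:J}(4) below, this identifies $\HC$ with the category of finitely generated weight modules.
\end{remark}

\section{Lower bounds for coinvariants via degeneration}\label{sec:lower}

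\subsection{The Jacquet functor}

Let $F$ be the function field of $G[[t]]$ and let $g\in G(F[[t]])$ be the tautological point. Let $\cU_{\geq j}\subset\cU(\naff_-)$ be the span of the elements of height at most $-j$. For a module $M$, put $M^{(j)}=\cU_{\geq j}M^g$. Fix an integer $j_0\geq1$ that exceeds all integer differences of roots of the polynomial $b$ in Lemma~\ref{thm:bfunction}.

\begin{defn}
The \emph{Jacquet space} of a module $M$ is the $F$-vector space $J(M)=M^g/M^{(j_0)}$. We call $M$ \emph{visible} if no non-zero submodule of $M$ maps to zero in $J(M)$. A submodule $A\subset M$ is \emph{dense} if $J(M/A)=0$.
\end{defn}

\begin{lemma}\label{thm:order}
If a submodule $A\subset M$ maps to zero in $J(M)$, then $A\subset\bigcap_jM^{(j)}$.
\end{lemma}
\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\xi M^{(j)}\subset M^{(j-\hgt\xi)}$ for homogeneous $\xi\in\gaff$. So $\bigoplus_jM^{(j)}/M^{(j+1)}$ is a $V$-module over $F$. It is generated over $\cU(\naff_-)$ by its degree zero part, which is $\naff_+$-invariant. Hence $b(D-j)$ vanishes in degree $j$. The induced filtration on $A^g$ defines a graded submodule. If this is non-zero, its lowest degree part is $\naff_+$-invariant, so $b(D)$ vanishes there too. The lowest degree is then a difference of roots of $b$, and so is less than $j_0$. This contradicts $A^g\subset M^{(j_0)}$.
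\end{proof}

\begin{prop}\label{thm:J}\leavevmode
\begin{enumerate}
\item $J$ is right exact and commutes with filtered colimits. There is a constant $C_0$ such that $\dim J(M)\leq C_0C^N\dim E$ whenever $M$ is generated by an $N$-frame $E$.
\item $V$ is visible, and submodules of visible modules are visible. Every module $M$ has a visible quotient $M^{\mathrm{vis}}$ with $J(M^{\mathrm{vis}})=J(M)$, through which all morphisms to visible modules factor.
\item If $W$ is visible, then $\dim_\CC\Hom(M,W)\leq\dim_FJ(M)\cdot\dim_FJ(W)$.
\item If $W$ is visible and $K$-integrable, then every finite subset of $W$ lies in a frame that is stable under all $L_j$, $j\geq0$. In particular, $W$ is M\"obius.
\item For every $N$-frame $E$ there is a finite subset of $\CC$ that contains the conformal weights occurring in the image of any $\fh_N$-linear map from $E$ to a visible $K$-integrable module.
\end{enumerate}
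\end{prop}
\begin{proof}
(1) The first statement is clear. For the bound, apply Proposition~\ref{thm:upper} with $r=1$, $z_1=0$ and no point $p_+$, so that $\fo=\naff_-$. Then take $C_0=\dim\cU(\naff_-)/\cU_{\geq j_0}$.

(2) The group $G[[t]]$ acts on $V$, so $V^g\cong V\otimes F$ and $J(V)\neq0$. As $V$ is simple, it is visible. The claim about submodules follows from functoriality. Let $M^{\mathrm{vis}}$ be the quotient of $M$ by the sum of all submodules that map to zero in $J(M)$. Its properties follow from right exactness.

(3) We show that $\Hom(M,W)\otimes F\to\Hom_F(J(M),J(W))$ is injective. For $\xi\in\g[t]$, let $\partial_\xi$ be the derivation of $F$ with $\partial_\xi g=-\xi g$. The operator $\xi\otimes1+1\otimes\partial_\xi$ on $M\otimes F$ commutes with the twisted action of $\gaff$. So it descends to $J(M)$, naturally in $M$. Suppose that $\sum_ic_iJ(f_i)=0$ is a shortest relation with the $f_i$ linearly independent and $c_1=1$. Commuting with these operators gives $\sum_i(\partial_\xi c_i)J(f_i)=0$, which is shorter. So $\partial_\xi c_i=0$ for all $\xi$, and $c_i\in\CC$. The image of $\sum_ic_if_i$ then maps to zero in $J(W)$, so $\sum_ic_if_i=0$. This is a contradiction.

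(4) We may assume that $W$ is finitely generated. Fix $N$ and a finite set $\Lambda$ of simple $\fk$-modules. Let $W(\Lambda,N)$ be the space of vectors with $\fk$-types in $\Lambda$ that are annihilated by $t^N\g[t]$ and by all products of positive modes of $\fk$ of total degree at least $N$. Every finite subset lies in such a space. This space is spanned by images of the $N$-frames $\cU(\fk[t])\otimes_{\cU(\fk)}\pi$, $\pi\in\Lambda$, taken modulo the terms of degree at least $N$. So it is finite-dimensional by (1) and (3). Since $[L_j,x_l]=-lx_{l+j}$, it is stable under $L_j$ for $j\geq0$. The required frame is $\cU(\fk[t])W(\Lambda,N)$.

(5) Every such map factors through $P(E)^{\mathrm{vis}}$, which is graded by (4).
\end{proof}

From now on, frames inside visible modules are chosen to be stable under the $L_j$ with $j\geq0$.

\subsection{Blocks and visibility}

The next result is the key step of the paper. It shows that $J$ detects everything that can be detected by a block.

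\begin{theorem}\label{thm:key}
Let $M_1,\dots,M_n$, $n\geq2$, be graded $K$-integrable modules, and let $W$ be graded and visible. Let $\Psi$ be a block of type $\binom W{M_1,\dots,M_n}$ at a point $z$. If a submodule $A\subset M_1$ maps to zero in $J(M_1)$, then $\Psi$ vanishes on $A\otimes M_2\otimes\dots\otimes M_n$.
\end{theorem}
\begin{proof}
Suppose not. We may replace $A,M_2,\dots,M_n$ by finitely generated submodules. Then $J(A)$ is finite-dimensional. As $J$ commutes with filtered colimits, we may also assume that $M_1$ is finitely generated. Choose $N$-frames generating the $M_i$. Passing to direct summands and shifting the gradings, we may regard all modules as $\ZZ$-graded.

\emph{Step 1: an invariant functional.} The components of $\Psi(A\otimes M_2\otimes\dots\otimes M_n)$ span a non-zero submodule of $W$. So some linear functional $\ell$ on $J(W)$ does not vanish on all of them. For homogeneous $m$, put
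\[
\Psi_\tau(m)=\sum_h\tau^{h-\wt m}\,\Psi(m)_h\in W((\tau)).
\]
This satisfies the Ward identities for the points $\tau z_i$. Let $\Omega=F((\tau))$, and let $\fo$ be the Lie algebra of Section~\ref{sec:upper} for these points, without $p_+$. Put $g_i(t_i)=g(\tau z_i+t_i)\in G(\Omega[[t_i]])$.

For $\xi\in\fo$, the function $g\xi g^{-1}$ is an infinite sum of terms $x\otimes t^j\varphi$. The Ward identities for these terms can be summed, because they converge $\tau$-adically. The central terms in $\Ad_g\xi$ and $\sum_i\Ad_{g_i}\xi$ agree by the residue theorem. So $\Psi_\tau$ intertwines the actions of $\fo$ on $\bigotimes_iM_i^{g_i}$ and on $W^g((\tau))$.

The expansions at $\infty$ of elements of $\fo$ lie in the completion of $\naff_-$. So $\fo$ acts on the finite-dimensional space $E_\infty=\cU(\naff_-)/\cU_{\geq j_0}$ by $\xi\cdot y=-y\xi$. Put
\[
X=M_1^{g_1},\qquad Y=M_2^{g_2}\otimes\dots\otimes M_n^{g_n}\otimes E_\infty .
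\]
The formula $f(m\otimes y)=\ell(y\Psi_\tau(m))$, for $m\in\bigotimes_iM_i$ and $y\in E_\infty$, defines an $\fo$-invariant functional $X\otimes Y\to\Omega$. It does not vanish on $A\otimes Y$.

\emph{Step 2: generic twists.} Let $\Omega'$ be the fraction field of the union of the completed local rings at the identity of the jet groups $G(\CC[t]/t^l)^n$, $l\geq1$, taken over $\Omega$. Let $(\gamma_i)$ be the tautological point. Since $M_i$ is smooth, $\gamma_i^{-1}$ acts on it as a formal power series, and it intertwines the twists by $\gamma_ig_i$ and by $g_i$. We replace $g_i$ by $\gamma_ig_i$, replace $f$ by $f\circ\bigotimes_i\gamma_i^{-1}$, and extend scalars to $\Omega'$. The new functional is invariant. It does not vanish on $A\otimes Y$, because its constant term is the old one. Moreover, $(g_i)$ is now generic over $\Omega$. In particular, $X$ is obtained from $M_1^g$ by an extension of scalars, so Lemma~\ref{thm:order} gives
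\begin{equation}\label{eq:deep}
A\subset\bigcap_j\cU_{\geq j}X .
\end{equation}

\emph{Step 3: degeneration.} Translate $t$ so that $X$ is inserted at $0$. Then $\fo=\naff_-\oplus\fo_+$, where $\fo_+$ consists of the elements that are regular at $0$ with value in $\fb_+$. Let $R$ be the local ring of $\Omega'[q]$ at $q=0$. Let $Q$ be the quotient of $X\otimes Y\otimes R$ by the images of the operators
\begin{equation}\label{eq:ops}
\xi\otimes1+q^{-\hgt\xi}\,1\otimes\xi\quad(\xi\in\naff_-\text{ homogeneous}),\qquad
\sum_{a\geq0}q^a\eta_a\otimes1+1\otimes\eta\quad(\eta\in\fo_+),
\end{equation}
where $\eta_a$ is the component of height $a$ in the expansion of $\eta$ at $0$.

Embed $R$ in $\Omega'((s))$ by $q=\mathrm e^s$, and put $f_q(m\otimes y)=f(\mathrm e^{sD}m\otimes y)\in\Omega'[[s]]$, where $D$ acts on the twisted module $X$. Since $\mathrm e^{sD}\xi=q^{-\hgt\xi}\xi\,\mathrm e^{sD}$, the map $f_q$ descends to $Q$. Setting $s=0$ shows that it does not vanish on $A\otimes Y$. On the other hand, the first family in \eqref{eq:ops} shows that $\cU_{\geq j}X\otimes Y$ maps into $q^jQ$. By \eqref{eq:deep}, the image of $A\otimes Y$ lies in $\bigcap_jq^jQ$. Krull's intersection theorem will therefore give a contradiction, once we know that $Q$ is finitely generated over $R$.

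Give $X\otimes Y$ the PBW filtration, with $E_\infty$ in degree zero. Then $\gr Q$ is a quotient of the quotient $\overline Q$ of $\gr(X\otimes Y)\otimes R$ by the symbols of the operators \eqref{eq:ops}. For each $i$ and all large $l$ there are rational functions with a pole of order exactly $l$ at the $i$th point, which vanish to order $N$ at the other points and at $\infty$. The corresponding $R$-linear combinations of \eqref{eq:ops} express the modes $x\otimes t_i^{-l}$ through modes with poles of lower order. So only finitely many modes are needed, and each graded piece of $\overline Q$ is finitely generated over $R$.

Setting $q=0$ in \eqref{eq:ops} shows that $\overline Q/q\overline Q$ is a quotient of
\[
(\gr X/\naff_-\gr X)\otimes(\gr Y/\fo'\gr Y),\qquad\fo'=\{\eta\in\fo_+\mid\eta(0)\in\fn_+\}.
\]
Both factors are finite-dimensional by Proposition~\ref{thm:upper}, applied with $p_+=0$ in the second case. By Nakayama's lemma, almost all graded pieces of $\overline Q$ vanish. Hence $Q$ is finitely generated.
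\end{proof}

Of course, the theorem holds equally for each of the other tensor factors. Applying it to the quotients $M_i/A_i$, one at a time, gives the following.

\begin{cor}\label{thm:dense}
In the situation of Theorem~\ref{thm:key}, let $A_i\subset M_i$ be dense submodules. A block that vanishes on $A_1\otimes\dots\otimes A_n$ is zero.
\end{cor}

\section{Intertwining operators and fusion products}\label{sec:fusion}

\begin{defn}
Let $\cS$ be the category of visible $K$-integrable modules $M$ with $\dim J(M)<\infty$.
\end{defn}

The category $\cS$ contains $V$ and all finitely generated submodules of its objects. Every object has a finitely generated dense submodule. We do not assume that $\cS$ is abelian, or that its objects are finitely generated.

\subsection{Bundles of conformal blocks}

Let $M_1,\dots,M_n\in\cS$ be generated by $N$-frames $E_i$, and put $E=\bigotimes_iE_i$. For any $l\in\ZZ$ and $l'\geq0$, there is a function $\varphi$ that agrees with $t_i^l$ to order $l'$ at $z_i$ and vanishes to order $l'$ at the other $z_j$. It can be chosen with coefficients whose only denominators are the differences $z_i-z_j$. By \eqref{eq:ward}, we then have
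\begin{equation}\label{eq:reduce}
\Psi(x_l^{(i)}m)=(x\otimes\varphi)\Psi(m)
\end{equation}
for $l'$ large, depending only on $m$. So a block is determined by its restriction $\psi$ to $E$.

With $p=\prod_i(t-z_i)^N$, this restriction satisfies the Ward identities for $\fk[t]$ and is annihilated by $\g\otimes p\,\CC[t]$. These conditions make sense for a map $\psi\colon E\to W\hten R$, where $R$ is any $\CC[z_1,\dots,z_n]$-module. We call such maps \emph{equivariant}, and we write $\psi_h$ for the component of $\psi$ that raises conformal weights by $h$.

\begin{lemma}\label{thm:recursion}
Let $W$ be visible and $K$-integrable, and let $\psi$ be equivariant.
\begin{enumerate}
\item There is a finite set $H\subset\CC$, depending only on $E$, such that $\psi_h=0$ for $h\notin H+\ZZ_{\geq0}$, and such that $\psi=0$ whenever $\psi_h=0$ for all $h\in H$.
\item If $W\in\cS$, there are finite-dimensional subspaces $S_h\subset\Hom(E,W)$, independent of $R$ and $\psi$, with $\psi_h\in S_h\otimes R$. There is also a fixed set of at most $C_0C^{nN}\dim E\cdot\dim J(W)$ coordinates of the $\psi_h$ whose vanishing forces $\psi=0$.
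\end{enumerate}
\end{lemma}
\begin{proof}
Write $p=\sum_lp_lt^{nN-l}$, where $p_l$ is homogeneous of degree $l$ in the $z_i$. Equivariance means that
\begin{align*}
x_j\psi_h(e)-\psi_h(x_je)&=\sum_i\sum_{0\leq l<j}\tbinom jlz_i^{j-l}\psi_{h-j+l}(x_l^{(i)}e),&&x\in\fk,\ j\geq0,\\
x_j\psi_h(e)&=-\sum_{l>0}p_l\,x_{j-l}\psi_{h-l}(e),&&x\in\g,\ j\geq nN.
\end{align*}
These equations have the form $\delta\psi_h=\sum_{|\alpha|>0}z^\alpha\delta_\alpha\psi_{h-|\alpha|}$, where $\alpha$ is a multi-index and the linear maps $\delta,\delta_\alpha$ do not depend on $R$ or $\psi$. The kernel of $\delta$ is $\Hom_{\fh_{nN}}(E,W)$, where $E$ is an $nN$-frame under the diagonal action. The lowest non-zero $\psi_h$ in each coset of $\ZZ$ lies in $\ker\delta\otimes R$. So (1) follows from Proposition~\ref{thm:J}(5).

If $W\in\cS$, then $\dim\ker\delta\leq C_0C^{nN}\dim E\cdot\dim J(W)$ by Proposition~\ref{thm:J}(1) and (3). Define $S_h$ inductively as the degree $h$ part of $\delta^{-1}\bigl(\sum_\alpha\delta_\alpha S_{h-|\alpha|}\bigr)$, starting with $S_h=0$ for $h\notin H+\ZZ_{\geq0}$. For the coordinates, take homogeneous functionals that restrict to a basis of $(\ker\delta)^*$.
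\end{proof}

\begin{prop}\label{thm:bundle}
Let $M_1,\dots,M_n,W\in\cS$, $n\geq2$. There is a finitely generated projective $\cO_n$-module $Q$ such that the $R$-valued blocks of type $\binom W{M_1,\dots,M_n}$ are naturally identified with $\Hom_{\cO_n}(Q,R)$. It has a flat connection with regular singularities. The flat sections of the dual bundle are the holomorphic families of blocks with $\partial_{z_i}\Psi=\Psi\circ L^{(i)}_{-1}$. If each $M_i$ has a dense submodule generated by an $N$-frame $E_i$, then
\begin{equation}\label{eq:rank}
\operatorname{rank}Q\leq C_0C^{nN}\dim J(W)\prod_i\dim E_i .
\end{equation}
\end{prop}
\begin{proof}
Assume first that each $M_i$ is generated by $E_i$. Every block defines an $\cO_n$-linear map on $\cO_n\otimes\bigoplus_hW_{[h]}^*\otimes\bigotimes_iM_i$. Let $Q$ be the quotient by the intersection of the kernels of all these maps. By Lemma~\ref{thm:recursion} and \eqref{eq:reduce}, each component $\Psi(m)_h$ lies in a finite-dimensional subspace of $W_{[h]}$ that is independent of $\Psi$, and the set of possible $h$ has a uniform lower bound. So the quotient map is itself a block, and it is universal.

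Let $Q_0\subset Q$ be the $\CC[z_1,\dots,z_n]$-span of the coordinates of its restriction to $E$. It generates $Q$ by \eqref{eq:reduce}. Apply Lemma~\ref{thm:recursion}(2) with $R$ equal to $Q_0$ modulo the distinguished coordinates. This shows that those coordinates generate $Q_0$, which gives finite generation and \eqref{eq:rank}.

If $\Psi$ is a block with values in $R$, then $\Psi+\epsilon\,\Psi\circ L_{-1}^{(i)}$ is a block with values in $R[\epsilon]/\epsilon^2$, on which $z_i$ acts as $z_i+\epsilon$. This follows from $[L_{-1},x\otimes\varphi]=-x\otimes\varphi'$. Hence the commuting operators $\nabla_i=\partial_{z_i}+L^{(i)}_{-1}$ descend to $Q$. A finitely generated $\cO_n$-module with a connection is projective.

By \eqref{eq:virward}, $Q_0$ is stable under $\sum_iz_i^j\nabla_i$ for all $j\geq0$. Taking linear combinations with polynomial coefficients, it is stable under $\prod_{l\neq i}(z_i-z_l)\nabla_i$. So the connection is regular at the generic point of each diagonal. By \eqref{eq:virward} with $j=0$, the operator $\sum_iz_i\nabla_i$ preserves the span of the coordinates of the $\psi_h$, $h\in H$. This span is finite-dimensional and generates $Q$. So the connection is regular at the generic point of the hyperplane at infinity in $\PP^n$. By Deligne's criterion \cite[II.4.1]{De}, it has regular singularities.

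In general, blocks are represented by the colimit $Q$ of the bundles attached to finitely generated submodules of the $M_i$. The transition maps are horizontal, so they have constant rank. If the bundle attached to the dense submodules did not surject onto $Q$, the cokernel would have a non-zero fibre. This would give a block contradicting Corollary~\ref{thm:dense}. So $Q$ is a quotient of that bundle, and the claims follow.
\end{proof}

We refer to the flat sections of the dual of $Q$ as \emph{flat blocks}. Every block at a point extends uniquely to a multivalued flat block. For $n=2$, flat blocks are the functions $\mathrm e^{z_2L_{-1}}\cY(m_1,z_1-z_2)m_2$, where $\cY$ is an intertwining operator.

\subsection{The fusion product}

\begin{prop}\label{thm:fusion}
For $M_1,M_2\in\cS$ there are an object $M_1\fuse M_2\in\cS$ and a block at $(1,0)$ with this target, through which every block at $(1,0)$ with visible $K$-integrable target factors uniquely. The components of the universal block span $M_1\fuse M_2$.
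\end{prop}
\begin{proof}
Let $(\Psi^\alpha,W^\alpha)$ run through the isomorphism classes of blocks whose components span a visible $K$-integrable target. By Lemma~\ref{thm:recursion}(1), the family $\Psi=(\Psi^\alpha)$ is lower truncated. It is therefore a block with target $\bigoplus_h\prod_\alpha W^\alpha_{[h]}$. By Lemma~\ref{thm:blocks}(2), its components span a $K$-integrable module $W$. Every non-zero submodule of $W$ has non-zero image in some $W^\alpha$, so $W$ is visible, and hence graded. The universal property holds by construction.

It remains to bound $J(W)$. Choose frames $E_i$ that generate dense submodules of the $M_i$. Let $W_0\subset W$ be generated by the finite-dimensional spaces $\psi_h(E)$, $h\in H$. The induced block with target $(W/W_0)^{\mathrm{vis}}$ vanishes on $E$ by Lemma~\ref{thm:recursion}(1), and so it vanishes by Corollary~\ref{thm:dense}. Hence $J(W/W_0)=0$, and $J(W)$ is a quotient of the finite-dimensional space $J(W_0)$.
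\end{proof}

\subsection{Composition of blocks}

Let $\Psi$ and $\Phi$ be flat blocks of types $\binom X{N_1,\dots,N_r}$ and $\binom W{M_1,\dots,X,\dots,M_n}$, with all modules in $\cS$ and with $X$ in the $i$th position. Their composite is the series
\begin{equation}\label{eq:compose}
\Phi\circ_i\Psi=\sum_h\Phi\bigl(\dots\otimes\Psi(-;\epsilon w)_h\otimes\dots;z\bigr),
\end{equation}
where $(z,w)$ ranges over a small polydisc $U$ of pairs of configurations. By \eqref{eq:virward} with $j=0$, this is a lower truncated series in complex powers of $\epsilon$ and in $\log\epsilon$.

\begin{prop}\label{thm:compose}\leavevmode
\begin{enumerate}
\item For small $\epsilon\neq0$, each component of \eqref{eq:compose} converges in a finite-dimensional subspace of $W$. The sum is a flat block at $(z_1,\dots,z_i+\epsilon w_1,\dots,z_i+\epsilon w_r,\dots,z_n)$.
\item Composition is associative, both for nested and for disjoint insertions.
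\item If $\Psi$ is the universal block with target $X=N_1\fuse N_2$, then $\Phi\mapsto\Phi\circ_i\Psi$ is a bijection onto the flat blocks of the resulting type.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The series satisfies the Ward identities. To see this, expand the function $\varphi$ in powers of $\epsilon$, apply the identities for $\Phi$ termwise, and then apply those for $\Psi$. The series is also formally flat, by the flatness of $\Phi$ and $\Psi$ and by \eqref{eq:virward} with $j=-1$.

Restrict it to frames and reduce modulo a power of $\epsilon$. The result is a finite sum, and an equivariant map in the sense of Lemma~\ref{thm:recursion}. The bounds in that lemma do not depend on the power of $\epsilon$. So the restricted series takes values in $W\hten\cR$, where $\cR=\cO(U)((\epsilon))[\epsilon^\CC,\log\epsilon]$. By \eqref{eq:reduce}, the whole series does. It is thus a flat element of $\Hom(Q,\cR)$.

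Since $Q$ has regular singularities, its pullback near $\epsilon=0$ has a fundamental matrix $A(z,w,\epsilon)\epsilon^B$, where $A$ is meromorphic along $\epsilon=0$ and invertible, and $B$ is constant. So the convergent flat blocks form an $\cR$-basis of $\Hom(Q,\cR)$. The coefficients of a flat element in this basis are annihilated by all derivatives, and hence are constants. This proves (1).

(2) A double composite depends on two small parameters $\epsilon_1,\epsilon_2$. Near $\epsilon_1=\epsilon_2=0$, the diagonals pull back to the normal crossing divisor $\epsilon_1\epsilon_2=0$. By regularity, the components of a flat block are finite sums of convergent power series in $\epsilon_1,\epsilon_2$, multiplied by complex powers and logarithms of these variables. So a flat block is determined by its double expansion, and this can be computed in either order. The two ways of composing give the same double series.

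(3) The map is injective because the components of $\Psi$ span $X$. For surjectivity we relabel, and consider a flat block $\Theta$ of type $\binom W{M_1,\dots,M_n}$, $n\geq3$, which we wish to factor through $M_1\fuse M_2$. By injectivity, factorisations for finitely generated submodules of $M_3,\dots,M_n$ glue. So we may assume that these modules are finitely generated.

Put $z_1=z_2+\epsilon$ and let $(z_2,\dots,z_n)$ range over a small polydisc $U$. Let $Z$ be the space of linear maps $\phi\colon M_3\otimes\dots\otimes M_n\to W\hten\cO(U)$. By the residue theorem, the formula
\[
(x_j\phi)(m)=\xi\phi(m)-\phi(\xi m),\qquad\xi=x\otimes(t-z_2)^j,
\]
defines a representation of the modes on $Z$, of level $k$. Expanding $\Theta(m_1\otimes m_2\otimes-)$ along $\epsilon=0$ gives a series $\cY(m_1,\epsilon)m_2$ with coefficients in $Z$.

This series is lower truncated, and it involves only finitely many powers of $\log\epsilon$ and classes of exponents modulo $\ZZ$. Indeed, choose frames containing $m_1$ and $m_2$, and frames generating $M_3,\dots,M_n$. The coordinates of $\Theta$ on these frames lie in the finitely generated module $Q_0$. The remaining coordinates of $\Theta(m_1\otimes m_2\otimes-)$ are obtained from them by \eqref{eq:reduce} with $i\geq3$, which introduces no poles at $\epsilon=0$.

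The Ward identities of $\Theta$ for $(t-z_2)^j$ and $(t-z_1)^j$ are the commutator and associator formulae for $\cY$ and the currents. Flatness in $z_1$ is the $L_{-1}$-derivative property. Let $X_0\subset Z$ be the span of the coefficients of $\cY$. The proof of Lemma~\ref{thm:blocks}, with the order in $\epsilon$ in place of the conformal weight, shows that $X_0$ is smooth and $K$-integrable, and that $\cY$ satisfies the Jacobi identity for $\Vk$. This identity for $a\in\Imax$ shows that $X_0$ is a $V$-module. For the conformal vector, it shows that $X_0$ is graded. So $\cY$ is an intertwining operator with target $X_0$.

Now consider the evaluation map $X_0\otimes M_3\otimes\dots\otimes M_n\to W\hten\cO(U)$. It satisfies the Ward identities for $(t-z_2)^j$ by the definition of the action. Those for $(t-z_i)^{-j}$, $i\geq3$, follow from the identities for $\Theta$ and the commutator formula for $\cY$. It is flat, by the flatness of $\Theta$ and the commutator formula for $L_{-1}$. It vanishes on no non-zero submodule of $X_0$, so $X_0$ is visible by Theorem~\ref{thm:key}. Hence $\cY$ factors through a morphism $M_1\fuse M_2\to X_0$. Composing this morphism with the evaluation map gives the required flat block $\Phi$.
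\end{proof}

For three insertions at $(z_1,z_2,0)$, the differential equation has no singularities other than the diagonals. So products and iterates of intertwining operators converge in the usual domains $|z_1|>|z_2|>0$ and $|z_2|>|z_1-z_2|>0$.

\begin{theorem}\label{thm:braided}
The fusion product makes $\cS$ a braided monoidal category with unit $V$ and twist $\mathrm e^{2\pi\mathrm iL_0}$. Fusion products of surjective morphisms are surjective.
\end{theorem}
\begin{proof}
Let $T$ be a bracketed fusion product of $M_1,\dots,M_n$. Composing universal blocks, with positive real $\epsilon$, and applying Proposition~\ref{thm:compose}(3) repeatedly gives a bijection $\iota_T$ from $\Hom(T,W)$ to the space of flat blocks on the contractible real chamber $z_1>\dots>z_n$. It is natural in all modules. By Proposition~\ref{thm:compose}(2), it does not depend on the order in which the compositions are performed.

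Define the associator by comparing the two bijections for $n=3$. Define the braiding by parallel transport along the positive half turn for $n=2$, and the unitors by inserting the vacuum. Composition commutes with parallel transport in each of its two arguments, because \eqref{eq:compose} is holomorphic in $(z,w)$. It also commutes with inserting the vacuum. So an associator or a braiding, applied to any part of a bracketed product, corresponds under the $\iota_T$ to parallel transport along the corresponding path of configurations.

The pentagon axiom now holds because all of its paths lie in the real chamber. The two sides of each hexagon axiom give homotopic paths. The triangle axiom holds because a block is independent of the position of an inserted vacuum. The balancing identity for $\mathrm e^{2\pi\mathrm iL_0}$ is obtained by integrating \eqref{eq:virward}, with $j=0$, along a full rotation. Finally, the statement on surjections follows from the last sentence of Proposition~\ref{thm:fusion}.
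\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{Non-degenerate pairings}

We suppress associators and unitors, and denote the braiding of $\cS$ by $\beta$. By Lemma~\ref{thm:blocks}(3), morphisms $e\colon Y\fuse X\to V$ in $\cS$ correspond to invariant pairings. If the pairing is non-degenerate, then $e$ can be cancelled: $e\circ(1\fuse f)=0$ implies $f=0$, and so does $e\circ(f\fuse1)=0$.

\begin{theorem}\label{thm:rigid}
Let $X,Y\in\cS$, and let $e\colon Y\fuse X\to V$ correspond to a non-degenerate pairing. Then $e$ is the evaluation morphism of a duality between $X$ and $Y$.
\end{theorem}
\begin{proof}
We may assume that $X\neq0$. Put $e_0=1_V$, and define $e_n\colon Y^{\fuse n}\fuse X^{\fuse n}\to V$ by $e_n=e\circ(1_Y\fuse e_{n-1}\fuse1_X)$. Naturality of the braiding and the hexagon axioms give
\begin{equation}\label{eq:slide}
e_2\circ(1\fuse1\fuse\beta_{X,X})=(e\fuse e)\circ(1\fuse\beta_{X,Y}^{-1}\fuse1)=e_2\circ(\beta_{Y,Y}\fuse1\fuse1).
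\end{equation}
The braid group $B_n$, with generators $T_1,\dots,T_{n-1}$, acts on $X^{\fuse n}$. By \eqref{eq:slide}, a braid acting on $X^{\fuse n}$ can be moved across $e_n$ to a braid acting on $Y^{\fuse n}$. Hence
\[
\mathcal I_n=\{a\in\CC B_n\mid e_n\circ(1\fuse a)=0\}
\]
is a two-sided ideal.

By the bijections $\iota_T$ and the bound \eqref{eq:rank}, the dimension of $\Hom(Y^{\fuse n}\fuse X^{\fuse n},V)$ grows at most exponentially in $n$. So for some $n$, the $n!$ positive lifts $T_w$ of the permutations $w\in S_n$ are linearly dependent modulo $\mathcal I_n$. Choose $n$ minimal. Then $n\geq2$, because $e\neq0$.

Each $T_w$ is uniquely of the form $T_jT_{j+1}\cdots T_{n-1}T_{w'}$ with $1\leq j\leq n$ and $w'\in S_{n-1}$. So we have a relation
\[
\sum_{j\leq l}T_j\cdots T_{n-1}\,a_j\in\mathcal I_n,
\]
where the $a_j$ are linear combinations of the $T_{w'}$ and $a_l\neq0$. By minimality, $a_l\notin\mathcal I_{n-1}$. For $j<l$, the braid relations give
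\[
(T_l\cdots T_{n-1})^{-1}(T_j\cdots T_{n-1})=(T_j\cdots T_{n-1})(T_{l-1}\cdots T_{n-2})^{-1}\in B_{n-1}T_{n-1}B_{n-1}.
\]
Multiplying the relation by $(T_l\cdots T_{n-1})^{-1}$, we obtain
\begin{equation}\label{eq:relation}
a_l+\sum_{j<l}a_j'\,T_{n-1}\,a_j''\in\mathcal I_n,\qquad a_j',a_j''\in\CC B_{n-1}.
\end{equation}

Put $Z=Y^{\fuse(n-1)}\fuse X^{\fuse(n-1)}$, so that $e_n$ has domain $Y\fuse Z\fuse X$. Let $\eta=e_{n-1}\circ(1\fuse a_l)\colon Z\to V$. This morphism is non-zero, and hence surjective because $V$ is simple. The first term of \eqref{eq:relation} contributes $e\circ(1_Y\fuse\eta\fuse1_X)$. In each of the other terms, move $a_j'$ across $e_n$, contract the inner $n-2$ pairs, and apply the first equality in \eqref{eq:slide}. The result has the form $(e\fuse e)\circ(1_Y\fuse\varphi_j\fuse1_X)$ with $\varphi_j\colon Z\to X\fuse Y$. So, with $\varphi=-\sum_j\varphi_j$, we have
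\[
(e\fuse e)\circ(1_Y\fuse\varphi\fuse1_X)=e\circ(1_Y\fuse\eta\fuse1_X).
\]
Cancelling $e$ in each of the two possible ways gives
\begin{equation}\label{eq:zigzag}
(1_X\fuse e)\circ(\varphi\fuse1_X)=\eta\fuse1_X,\qquad(e\fuse1_Y)\circ(1_Y\fuse\varphi)=1_Y\fuse\eta .
\end{equation}

It remains to show that $\varphi$ factors through $\eta$. Computing $(1_X\fuse e\fuse1_Y)\circ(\varphi\fuse\varphi)$ with each of the identities \eqref{eq:zigzag} gives $\eta\fuse\varphi=\varphi\fuse\eta$. Let $A\subset\ker\eta$ be a finitely generated submodule, so that $A\in\cS$. Then
\[
\varphi|_A\circ(1_A\fuse\eta)=\varphi|_A\fuse\eta=\eta|_A\fuse\varphi=0.
\]
Since $1_A\fuse\eta$ is surjective, $\varphi|_A=0$. Hence $\varphi=i\circ\eta$ for a morphism $i\colon V\to X\fuse Y$. Cancelling the surjections $\eta\fuse1_X$ and $1_Y\fuse\eta$ in \eqref{eq:zigzag} gives the two zigzag identities for $e$ and $i$.
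\end{proof}

\subsection{The category of Harish-Chandra modules}

We will use the following consequence of the uniqueness of duals. If $f\colon X'\to X$ is a morphism, and both $e\colon Y\fuse X\to V$ and $e\circ(1\fuse f)$ are evaluations of dualities, then $f$ is an isomorphism. The same holds with the roles of $X$ and $Y$ exchanged.

\begin{prop}\label{thm:identify}
The Harish-Chandra modules are exactly the rigid objects of $\cS$. Every contragredient of a Harish-Chandra module is isomorphic to its dual.
\end{prop}
\begin{proof}
By Lemma~\ref{thm:blocks}(3) and Theorem~\ref{thm:key}, any two $K$-integrable M\"obius modules with a non-degenerate invariant pairing are visible. Let $X$ be a Harish-Chandra module with contragredient $Y_0$. Then $X\in\cS$, and $Y_0$ is visible.

For each finitely generated submodule $Y\subset Y_0$, the quotient $X/Y^\perp$ pairs non-degenerately with $Y$, so it is visible. Hence $\dim J(X/Y^\perp)$ increases strictly whenever $Y^\perp$ decreases strictly. This dimension is bounded by $\dim J(X)$, so $Y^\perp=0$ for some $Y$. By Theorem~\ref{thm:rigid}, $X$ is rigid with dual $Y$. The same is true for every larger finitely generated submodule of $Y_0$. So $Y=Y_0$.

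Conversely, let $X\in\cS$ have a dual $X^*$. The zigzag identities show that no finitely generated submodule of $X$ or $X^*$ other than zero lies in a kernel of the corresponding pairing. So this pairing is non-degenerate, and $X^*$ is a contragredient of $X$. Let $A\subset X$ be a finitely generated dense submodule. By Corollary~\ref{thm:dense}, the pairing between $X^*$ and $A$ is still non-degenerate. So it is a duality by Theorem~\ref{thm:rigid}, and $A=X$. Thus $X$ is finitely generated, and it is a Harish-Chandra module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rigid objects of a braided monoidal category contain the unit and are closed under tensor products and duals. So Part (2), rigidity, and the statement on contragredients follow from Propositions~\ref{thm:fusion}, \ref{thm:compose} and \ref{thm:identify} and Theorem~\ref{thm:braided}. The operator $L_0$ is symmetric for every invariant pairing, so the twist is compatible with duals. This proves Part (3).

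Let $X\in\HC$ and let $A\subset X$ be a finitely generated submodule. Every finitely generated module $A'$ with $A\subset A'\subset A^{\perp\perp}$ pairs non-degenerately with $X^*/A^\perp$. By Proposition~\ref{thm:identify}, each such $A'$ lies in $\HC$ and is dual to $X^*/A^\perp$ under this pairing. Hence $A'=A$, and so $A=A^{\perp\perp}$. It follows that $X/A$ pairs non-degenerately with $A^\perp$. So $X/A$ lies in $\HC$ and, in particular, is visible.

Consequently $\dim J(X/A)$ decreases strictly along every strictly increasing chain of finitely generated submodules $A$. So all submodules of $X$ are finitely generated, all subquotients lie in $\HC$, and the length of $X$ is at most $\dim J(X)$. Finally, morphism spaces are finite-dimensional by Proposition~\ref{thm:J}(3). This proves Part (1).
\end{proof}

\begin{cor}
For every admissible level, the Harish-Chandra modules over the simple affine vertex operator algebra of $\fsl_{n+1}$, $n\geq1$, with respect to $GL_n$, and over that of $\fso_{n+1}$, $n\geq4$, with respect to $Spin_n$, form locally finite braided ribbon categories.
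\end{cor}
\begin{proof}
Combine Theorem~\ref{thm:main} with Proposition~\ref{thm:examples}(1).
\end{proof}

\end{document}
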